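\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainresult}[theorem]{Main Result}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\NN{\mathbb N_0}
\def\cN{\mathcal N}
\def\cE{\mathcal E}
\def\cJ{\mathcal J}
\def\ii{\mathrm i}
\def\one{\mathbf 1}
\def\rad{\mathrm{rad}}
\newcommand{\jp}[1]{\langle #1\rangle}

\title[Marcinkiewicz-type multipliers: a characterization]
{A characterization of Marcinkiewicz-type spectral multipliers on products of Euclidean spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 42B15; Secondary: 42B25, 42B30.}
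\keywords{Marcinkiewicz-type spectral multipliers, radial Fourier multipliers, Hankel multipliers, product spaces, Journ\'e's lemma.}

\begin{document}

\begin{abstract}
Let $L_1,\dots,L_N$ be the Laplacians on $\RR^{n_1},\dots,\RR^{n_N}$. We give necessary and sufficient conditions on $F$ for $F(\sqrt{L_1},\dots,\sqrt{L_N})$ to be bounded on $L^p$ of the product, when $n_i\ge4$ and $1<p<\min_i 2(n_i-1)/(n_i+1)$. The same conditions characterize boundedness on functions that are radial in each variable, for all $n_i\ge 2$ and $1<p<\min_i2n_i/(n_i+1)$. For $N=1$ these are theorems of Heo, Nazarov and Seeger and of Garrig\'os and Seeger. For $N\ge2$ the one-parameter criterion is not sufficient. There is one condition for each nonempty set of variables, and none of the $2^N-1$ conditions follows from the others.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

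This paper determines, in a range of exponents, exactly which functions of several commuting Euclidean Laplacians are bounded on $L^p$. The number of variables is arbitrary. We begin with the problem and its history, and then state the answer.

Let $X=\RR^{n_1}\times\dots\times\RR^{n_N}$ with $n_i\ge2$, and let $L_i=-\Delta_{x_i}$. For a bounded function $F$ on $(0,\infty)^N$, put
\[
T_F:=F\big(\sqrt{L_1},\dots,\sqrt{L_N}\big),\qquad
\widehat{T_Ff}(\xi)=F(|\xi_1|,\dots,|\xi_N|)\widehat f(\xi).
\]
The basic problem is to decide from $F$ whether $T_F$ is bounded on $L^p(X)$. By duality we may take $1<p<2$, and throughout we write
\[
\alpha:=1/p-1/2 .
\]
Three lines of earlier work bear on this problem.

\textbf{i)} For $N\ge2$ there are many sufficient conditions of Marcinkiewicz type, that is, smoothness conditions invariant under separate dilations of the variables. See Gundy and Stein \cite{GuS} and Carbery and Seeger \cite{CS}. Following a question of Sikora \cite{Si}, Chen, Duong, Li, Ward and Yan \cite{CDLWY} proved such a theorem for general pairs of operators with finite propagation speed and restriction type estimates. They require more than $n_i/2$ derivatives in the $i$th variable. For recent endpoint results with one-dimensional factors see Bakas and Parissis \cite{BP}. These smoothness conditions are not necessary for boundedness on a given $L^p$.

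\textbf{ii)} For $N=1$ a necessary and sufficient condition is known. Heo, Nazarov and Seeger \cite{HNS} proved that, for $n\ge4$ and $1<p<2(n-1)/(n+1)$, the operator $T_F$ is bounded on $L^p(\RR^n)$ if and only if the rescaled dyadic pieces of $F$ have kernels bounded in $L^p$. Garrig\'os and Seeger \cite{GaS} had shown that this condition characterizes boundedness on radial functions for $1<p<2n/(n+1)$. Cladek \cite{Cl} obtained further results in dimensions three and four.

\textbf{iii)} For general multipliers one can pass from bounds on the dyadic pieces to a bound on their sum, at the price of some extra regularity. This is due to Carbery \cite{Ca} and Seeger \cite{Se} in one parameter, and to Carbery and Seeger \cite{CS} in several. A characterization cannot afford that price.

To our knowledge, no analogue of the results in ii) has been available for any $N\ge2$. We now describe the conditions that give one. Fix $\phi\in C_c^\infty((1/2,2))$ with $0\le\phi\le1$ and $\sum_{m\in\ZZ}\phi(2^{-m}\lambda)=1$ for $\lambda>0$. For $S\subseteq[N]:=\{1,\dots,N\}$, let $S'$ be its complement and $X_S=\prod_{i\in S}\RR^{n_i}$. We localize the variables in $S$ at scales $t\in(0,\infty)^S$ and freeze the others at $\rho\in(0,\infty)^{S'}$. This gives a kernel $K^S_{t,\rho}$ on $X_S$, defined by
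\[
\widehat{K^S_{t,\rho}}(\xi_S):=\prod_{i\in S}\phi(|\xi_i|)\;
F\big((t_i|\xi_i|)_{i\in S},\rho\big).
\]
Set
\begin{equation}\label{AS}
A_S(F):=\sup\Big\|\Big(\sum_\nu|a_\nu|^2\,|K^S_{t,\rho_\nu}|^2\Big)^{1/2}\Big\|_{L^p(X_S)},
\end{equation}
where the supremum is over all $t$, all finite sequences $(\rho_\nu)$, and all $(a_\nu)$ with $\sum|a_\nu|^2\le1$. The extreme cases are
\[
A_\emptyset(F)=\sup|F|,\qquad A_{[N]}(F)=\sup_t\big\|K_t^{[N]}\big\|_{L^p(X)}.
\]
We assume that $F$ is continuous. This loses nothing in the ranges of $p$ below, as explained in Section~\ref{sec:bessel}. Let $L^p_\rad(X)$ be the space of $L^p$ functions that are radial in each $x_i$. The following results are the special cases of Theorems~\ref{suff} and~\ref{nec} that hold unconditionally.

\begin{mainresult}\label{main1}
Let $N\ge1$, let $n_i\ge4$ for all $i$, and let
\[
1<p<\min_i\frac{2(n_i-1)}{n_i+1}.
\]
Then $T_F$ is bounded on $L^p(X)$ if and only if $A_S(F)<\infty$ for every $S\subseteq[N]$. Moreover
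\[
\|T_F\|_{L^p(X)\to L^p(X)}\approx\max_{S\subseteq[N]}A_S(F).
\]
\end{mainresult}

\begin{mainresult}\label{main2}
Let $N\ge1$, let $n_i\ge2$ for all $i$, and let $1<p<\min_i 2n_i/(n_i+1)$. Then
\[
\|T_F\|_{L^p_\rad(X)\to L^p_\rad(X)}\approx\max_{S\subseteq[N]}A_S(F).
\]
In particular, in the range of Main Result~\ref{main1}, $T_F$ is bounded on $L^p(X)$ as soon as it is bounded on $L^p_\rad(X)$.
\end{mainresult}

\begin{remark}
The literal analogue of the theorems in ii) would involve only $A_{[N]}$. That analogue is false for every $N\ge2$. In fact, for each nonempty $S$ there is an $F$ for which $A_S$ is the only infinite quantity (Proposition~\ref{indep}). For a concrete example take $N=2$ and
\begin{equation}\label{Fb}
F_b(\lambda_1,\lambda_2)=\phi(\lambda_1)\,\lambda_2^{\ii\lambda_1}\,(1+\log^2\lambda_2)^{-b/2}.
\end{equation}
Then $A_{[2]}(F_b)<\infty$ for $b\ge(n_1-1)\alpha$, but $T_{F_b}$ is bounded exactly when $b>n_1\alpha$ (Proposition~\ref{example}).
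\end{remark}

\begin{remark}
The ranges of $p$ are those of \cite{HNS} and \cite{GaS}, and we do not improve them for $N=1$. They enter only through one inequality on each factor, at a single frequency scale. Theorem~\ref{suff} holds whenever that inequality does. Thus any extension of its range extends Main Result~\ref{main1}, for all $N$ at once.
\end{remark}

The proof has three components.

(a) The part of a kernel at large radii satisfies an improved estimate on data that are spread over large balls. This idea comes from \cite{HNS}, as does its use together with an atomic decomposition.

(b) We need a covering lemma adapted to that estimate. The lemmas of Journ\'e \cite{J} and Pipher \cite{P} sum the measures of rectangles against a factor that decays with their depth in an open set. In \cite{CDLWY} this decay comes from spare derivatives of $F$, and here there are none. We must instead sum the measures of the \emph{enlarged} rectangles, and do so for every set of directions with a single choice of enlargement. Proposition~\ref{atoms} achieves this by choosing the enlargement to maximize a penalized density.

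(c) We argue by induction on $N$, for kernels with values in an auxiliary $L^p$ space. The short-range part is truncated at radii that vary from point to point, and we have no $L^2$ bound for it. We recover it from the full operator and the long-range parts by inclusion and exclusion.

The paper is organized as follows. Section~\ref{sec:prelim} contains notation and the one-parameter inequality. Section~\ref{sec:atoms} gives the atomic decomposition and the covering lemma. The general theorems are stated in Section~\ref{sec:theorems}. Section~\ref{sec:off} proves the estimate for large radii, and Section~\ref{sec:proofs} proves the theorems. Section~\ref{sec:appl} shows that the conditions are independent, and treats the multiplier \eqref{Fb} and Riesz-transform-like operators.

\section{Notation and preliminary results}\label{sec:prelim}

We write $\jp x=(1+|x|^2)^{1/2}$ and $\widehat f(\xi)=\int f(x)e^{-\ii x\cdot\xi}dx$. Hilbert spaces are separable, and their norms are written $|\cdot|$. Implicit constants may depend on the dimensions, the exponents and fixed cut-off functions. They never depend on a Hilbert space or on an auxiliary measure space.

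For $m\in\ZZ^S$ and $x\in X_S$, let $B(x,m)$ be the product of the open balls with centres $x_i$ and radii $2^{m_i}$. Put $2^mx=(2^{m_i}x_i)_{i\in S}$, and let $m+1$ mean that $1$ is added to each coordinate. For $\ell\in\NN^S$ put $|\ell|=\sum\ell_i$. We use the local quadratic means
\[
\cN^S_mg(x):=\Big(\frac1{|B(x_S,m)|}\int_{B(x_S,m)}|g(y_S,x_{S'})|^2\,dy_S\Big)^{1/2},
\]
which satisfy $\|\cN_m^Sg\|_2=\|g\|_2$.

Let $M$ be the uncentred maximal operator over products of balls. By iterating the Fefferman--Stein inequality \cite{FS}, $M$ is bounded on $L^r(X;\ell^2)$ for $1<r<\infty$.

Fix $\tilde\phi\in C_c^\infty((1/4,4))$ equal to $1$ on $[1/2,2]$. For $k\in\ZZ^N$ let $P_k$ have the multiplier $\prod_i\tilde\phi(2^{-k_i}|\xi_i|)$. The product Littlewood--Paley inequalities are
\begin{equation}\label{LP}
\Big\|\Big(\sum_k|P_kf|^2\Big)^{1/2}\Big\|_p\lesssim\|f\|_p,\qquad
\Big\|\sum_kP_kg_k\Big\|_p\lesssim\Big\|\Big(\sum_k|g_k|^2\Big)^{1/2}\Big\|_p.
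\end{equation}

\subsection{Spherical waves}\label{sec:bessel}
Let $\sigma_r$ be surface measure on the sphere of radius $r$ in $\RR^n$, and write $\widehat{\sigma_1}(\xi)=\cJ(|\xi|)$. Recall from \cite[Chapter VIII]{St} that for $s\ge0$,
\begin{equation}\label{bessel}
\cJ(s)=\sum_\pm e^{\pm\ii s}b_\pm(s),\qquad |b_\pm^{(m)}(s)|\le C_m\jp s^{-(n-1)/2-m},
\end{equation}
and that $s^{(n-1)/2}\cJ(s)=c\cos(s-c')+O(1/s)$ as $s\to\infty$, with $c\ne0$.

If $p<2n/(n+1)$, then $\cJ(|\cdot|)\in L^{p'}(\RR^n)$. So in the ranges of the Main Results, the Fourier transform of a function in $L^p_\rad(X)$ is given by an absolutely convergent integral where all $\xi_i\neq0$, and is continuous there. Hence a bounded Borel function $F$ with $A_{[N]}(F)<\infty$ agrees almost everywhere with a continuous function, which satisfies $A_\emptyset\lesssim A_{[N]}$. Note that $A_{[N]}(F)<\infty$ whenever $T_F$ is bounded on $L^p_\rad(X)$.

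\subsection{The spherical convolution inequality}
Let $h(y,z)$ be a function on $\RR^n\times\RR^n$ that is radial in $z$. We also write it as $h(y,r)$ with $r=|z|$. Put
\[
\Sigma h(x):=\int_{\RR^n}h(x-z,z)\,dz=\int_0^\infty\sigma_r*h(\cdot,r)(x)\,dr .
\]
Let $Q_m$ have the multiplier $\phi(2^{-m}|\xi|)$.

\begin{definition}
We say that $\RR^n$ satisfies $(\mathrm H_q)$ if
\[
\|Q_0\Sigma h\|_{L^q(\RR^n)}\le C\|h\|_{L^q(\RR^n\times\RR^n)}
\]
for all bounded, compactly supported $h$ as above. It satisfies $(\mathrm H_q^\rad)$ if this holds for those $h$ that are also radial in $y$.
\end{definition}

\begin{theorem}[\cite{HNS}]\label{hns}
If $n\ge4$ and $1\le q<2(n-1)/(n+1)$, then $\RR^n$ satisfies $(\mathrm H_q)$.
\end{theorem}

This is the main convolution inequality of \cite{HNS}. It is stated there as
\[
\Big\|\int_1^\infty\psi_\circ*\sigma_r*h(\cdot,r)\,dr\Big\|_q\lesssim
\Big(\int_1^\infty\|h(\cdot,r)\|_q^q\,r^{n-1}dr\Big)^{1/q},
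\]
where $\psi_\circ$ is a radial $C_c^\infty$ function with many vanishing moments, whose Fourier transform may be taken nonzero on $\{1/4\le|\xi|\le4\}$. The operator $Q_0$ is convolution with $\psi_\circ$ followed by an operator bounded on $L^q$. The range $r<1$ is covered by the inequalities of Minkowski and H\"older.

The radial version is elementary. The following argument is in the spirit of \cite{GaS}.

\begin{lemma}\label{radial}
If $n\ge2$ and $1<q<2n/(n+1)$, then $\RR^n$ satisfies $(\mathrm H^\rad_q)$.
\end{lemma}

\begin{proof}
Write $h=h(s,r)$ with $s=|y|$, and put $u=|x|$. Then
\[
Q_0\Sigma h(x)=c\iint h(s,r)(rs)^{n-1}\int_0^\infty\phi(\lambda)\cJ(r\lambda)\cJ(s\lambda)\cJ(u\lambda)\lambda^{n-1}d\lambda\,ds\,dr .
\]
By \eqref{bessel} and integration by parts, for every $D$ the inner integral is at most
\[
C_D(\jp r\jp s\jp u)^{-(n-1)/2}\sum_{\pm,\pm}\jp{u\pm r\pm s}^{-D}.
\]
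Let $\beta=(n-1)(1/q-1/2)$ and $\tilde h=|h|(rs)^{(n-1)/q}$. Since $\jp u\lesssim\jp{\max(r,s)}\jp{u\pm r\pm s}$, we obtain
\[
u^{(n-1)/q}|Q_0\Sigma h(x)|\lesssim\sum_{\pm,\pm}\iint\tilde h(s,r)\jp{\min(r,s)}^{-\beta}\jp{u\pm r\pm s}^{-2}\,ds\,dr .
\]
By Young's inequality, the part $r\le s$ has $L^q(du)$ norm at most $C\int_0^\infty\jp r^{-\beta}\|\tilde h(\cdot,r)\|_q\,dr$. This is $O(\|\tilde h\|_q)$, because $\beta q'>1$. The part $s\le r$ is symmetric.
\end{proof}

\section{Atomic decomposition and a covering lemma}\label{sec:atoms}

The first part of the next proposition is the decomposition of Chang and Fefferman \cite{CF}, written with balls so that it respects rotations. Parts (b) and (c) replace Journ\'e's lemma.

\begin{prop}\label{atoms}
Let $f_k$, $k\in\ZZ^N$, be continuous functions on $X$ with values in a Hilbert space, all but finitely many of them zero. Suppose that
\[
G:=\Big(\sum_k\big(\cN^{[N]}_{-k}f_k\big)^2\Big)^{1/2}\in L^p(X).
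\]
Then there are numbers $c_j\ge0$ and increasing open sets $O_j$, $j\in\ZZ$, and measurable functions $j(k,y)\in\ZZ$ and $\ell(k,y)\in\NN^N$, defined where $f_k(y)\ne0$, with the following properties. For $S\subseteq[N]$ and $\ell\in\NN^S$ put
\[
a^j_k:=f_k\one_{\{j(k,\cdot)=j\}},\qquad a_k^{j,S,\ell}:=a_k^j\one_{\{\ell(k,\cdot)_S=\ell\}}.
\]
\begin{itemize}
\item[(a)] We have $|O_j|\lesssim2^j$, \ $\sum_jc_j^p\lesssim\|G\|_p^p$, and $\big(\sum_k\|a^j_k\|_2^2\big)^{1/2}\lesssim2^{-j\alpha}c_j$.
\item[(b)] If $j(k,y)=j$, then $B(y,\ell(k,y)-k+2)\subseteq O_j$.
\item[(c)] For every $j$, every nonempty $S$ and every $\ell\in\NN^S$,
\[
\sum_{k_S}\int_X\Big(\sum_{k_{S'}}\big(\cN^S_{\ell-k_S}a_k^{j,S,\ell}\big)^2\Big)^{p/2}dx\lesssim c_j^p\prod_{i\in S}(\ell_i+2)^4 .
\]
\item[(d)] If all $f_k$ are radial in each variable, so are all $a_k^{j,S,\ell}$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: the levels.} Let $\lambda_j=\inf\{\lambda\ge0:|\{G>\lambda\}|\le2^j\}$ and $\Omega_j=\{G>\lambda_j\}$. These sets increase to $\{G>0\}$, and $|\Omega_j|\le2^j$. Put $c_j=2^{j/p}\lambda_{j-1}$. Then $\sum c_j^p\lesssim\|G\|_p^p$.

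If $f_k(y)\ne0$, then $G>0$ on $B(y,-k)$. Hence there is a least integer $j=j(k,y)$ such that
\begin{equation}\label{half}
|B(y,-k)\cap\Omega_j|>\tfrac12|B(y,-k)|.
\end{equation}

\emph{Step 2: the enlargements.} On each factor choose a radial $C_c^\infty$ probability density $\vartheta_i$ that is positive precisely on the open unit ball. Put $\vartheta_{i,m}=2^{-mn_i}\vartheta_i(2^{-m}\cdot)$. For $m\in\ZZ^N$ let
\[
\Theta_m=\bigotimes_{i=1}^N\vartheta_{i,m_i}*\vartheta_{i,m_i}.
\]
Then $\one_{B(0,m)}\lesssim|B(0,m)|\,\Theta_m\lesssim\one_{B(0,m+1)}$.

Fix $k,y$, let $j=j(k,y)$, and write $u_m=\Theta_m*\one_{\Omega_j}(y)$. By \eqref{half}, $u_{-k}\ge2\gamma$ for a fixed constant $\gamma>0$. Consider
\[
\Phi(\ell):=u_{\ell-k}-\frac\gamma N\sum_{i=1}^N\frac1{\ell_i+1},\qquad\ell\in\NN^N .
\]
We have $\Phi(0)\ge\gamma$, and $u_{\ell-k}\to0$ as $|\ell|\to\infty$ because $|\Omega_j|<\infty$. So $\Phi$ attains its maximum. Let $\ell(k,y)$ be the lexicographically first maximizer, and put $m=\ell(k,y)-k$. Comparing with $0$ and with $\ell(k,y)+e_i$ gives
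\begin{equation}\label{max}
u_m\ge\gamma,\qquad u_m-u_{m+e_i}\ge\frac{\gamma}{N(\ell_i(k,y)+2)^2}\quad\text{for all }i .
\end{equation}
These constructions commute with rotations of the factors, so (d) holds.

The first inequality in \eqref{max} shows that $\Omega_j$ has density bounded below in $B(y,m+2)$. Thus (b) holds with $O_j:=\{M\one_{\Omega_j}>c\}$ for a small fixed $c>0$. The $L^2$ boundedness of $M$ gives $|O_j|\lesssim2^j$.

By the minimality of $j$, at least half of $B(y,-k)$ lies in $O_j\setminus\Omega_{j-1}$. Fubini's theorem then gives
\[
\sum_k\|a_k^j\|_2^2\le2\int_{O_j\setminus\Omega_{j-1}}G^2\lesssim2^j\lambda_{j-1}^2=2^{-2j\alpha}c_j^2 .
\]
This completes (a).

\emph{Step 3: the covering estimate.} Fix $j$, $S$ and $\ell\in\NN^S$. Let $D_{i,\nu}$ be convolution in $x_i$ with $\vartheta_{i,\nu}-\vartheta_{i,\nu+1}$, and put $g_{i,\nu}=M(D_{i,\nu}\one_{\Omega_j})$.

Suppose that $\cN^S_{\ell-k_S}a^{j,S,\ell}_k(x)\ne0$. Then there is $y$ with $j(k,y)=j$, $\ell(k,y)_S=\ell$, and $x\in B(y,m)$, where $m=\ell(k,y)-k$. We have
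\[
\vartheta_{i,\nu}*\vartheta_{i,\nu}-\vartheta_{i,\nu+1}*\vartheta_{i,\nu+1}
=(\vartheta_{i,\nu}+\vartheta_{i,\nu+1})*(\vartheta_{i,\nu}-\vartheta_{i,\nu+1}).
\]
Hence $|u_m-u_{m+e_i}|$ is bounded by a constant times the mean of $|D_{i,m_i}\one_{\Omega_j}|$ over $B(y,m+1)$. By \eqref{max}, $x$ therefore belongs to
\[
U_{k_S}:=\big\{x:\ g_{i,\ell_i-k_i}(x)\ge c'(\ell_i+2)^{-2}\text{ for all }i\in S\big\},
\]
where $c'>0$ is fixed. This set does not depend on $k_{S'}$. Moreover
\[
\sum_{k_S}\one_{U_{k_S}}\lesssim\prod_{i\in S}(\ell_i+2)^4\sum_{\nu\in\ZZ}g_{i,\nu}^2 .
\]
Let $r=2|S|$. The Fefferman--Stein inequality and the Littlewood--Paley inequality in $x_i$ give $\|(\sum_\nu g_{i,\nu}^2)^{1/2}\|_r\lesssim|\Omega_j|^{1/r}$. By H\"older's inequality,
\begin{equation}\label{cover}
\sum_{k_S}|U_{k_S}|\lesssim2^j\prod_{i\in S}(\ell_i+2)^4 .
\end{equation}
Finally, the left side of (c) is at most
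\[
\Big(\sum_{k_S}|U_{k_S}|\Big)^{1-p/2}\Big(\sum_k\|a^j_k\|_2^2\Big)^{p/2}.
\]
Since $1-p/2=\alpha p$, part (c) follows from \eqref{cover} and (a).
\end{proof}

The mixed square and maximal functions in Step 3 are of the kind used for bi-parameter paraproducts in \cite{MPTT}.

\section{Multivariable spectral multiplier theorems}\label{sec:theorems}

In both theorems $F$ is bounded and continuous on $(0,\infty)^N$, $n_i\ge2$, and $1<p<2$.

\begin{theorem}\label{suff}
Suppose that each $\RR^{n_i}$ satisfies $(\mathrm H_{q_i})$ for some $q_i\in(p,2]$. Then
\[
\|T_Ff\|_p\lesssim\max_{S\subseteq[N]}A_S(F)\,\|f\|_p\qquad\text{for all }f\in L^p(X).
\]
If each $\RR^{n_i}$ satisfies $(\mathrm H^\rad_{q_i})$ instead, the same estimate holds for $f\in L^p_\rad(X)$.
\end{theorem}

\begin{theorem}\label{nec}
For every $S\subseteq[N]$ we have $A_S(F)\lesssim\|T_F\|_{L^p_\rad(X)\to L^p_\rad(X)}$.
\end{theorem}

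Main Results~\ref{main1} and~\ref{main2} follow from these two theorems, together with Theorem~\ref{hns} and Lemma~\ref{radial} respectively.

We prove the two cases of Theorem~\ref{suff} together. In the first case every function is called \emph{admissible}. In the second, a function is admissible if it is radial in each variable $y_i$. The hypothesis of the relevant case is assumed in Section~\ref{sec:off} and Section~\ref{sec:vv}.

\section{Off-diagonal estimates}\label{sec:off}

On each factor fix a radial $\psi_i\in C_c^\infty(\RR^{n_i})$, supported in the unit ball, such that $\widehat{\psi_i}$ vanishes to order $2n_i$ at the origin and has no zeros in $\{1/4\le|\xi|\le4\}$. A suitable power of the Laplacian applied to a narrow bump will do. For $k\in\ZZ^S$ let $\Psi_k$ be convolution on $X_S$ with $\bigotimes_{i\in S}2^{k_in_i}\psi_i(2^{k_i}\cdot)$.

For $h(y,z)$ on $X_S\times X_S$, radial in each $z_i$, put
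\[
\cE_kh:=\Psi_k\int_{X_S}h(\cdot-2^{-k}z,z)\,dz .
\]
The next lemma is a version of the estimate for large radii in \cite{HNS}. We deduce it from $(\mathrm H_q)$ or $(\mathrm H^\rad_q)$ alone. The means $\cN$ act in $y$.

\begin{lemma}\label{gain}
There is $\varepsilon>0$ with the following property. Let $k\in\ZZ^S$ and $\ell\in\NN^S$. Let $h$ be admissible, with values in a Hilbert space, and suppose that $h(y,z)=0$ unless $|z_i|\ge2^{\ell_i}$ for all $i\in S$. Then
\[
\|\cE_kh\|_{L^p(X_S)}\lesssim2^{-\varepsilon|\ell|}\,\|\cN^S_{\ell-k}h\|_{L^p(X_S\times X_S)}.
\]
\end{lemma}

\begin{proof}
First consider one factor $\RR^n$, with exponent $q=q_i$, and scalar $h$. By dilation we may take $k=0$. By approximation we may take $h$ bounded and compactly supported.

Rescaling the hypothesis gives $\|Q_m\Sigma h\|_q\lesssim2^{-mn/q'}\|h\|_q$. The multiplier $\widehat\psi(\xi)\tilde\phi(2^{-m}|\xi|)$ has a kernel with $L^1$ norm $O(\min(2^{2nm},2^{-m}))$. Summing in $m$, we obtain
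\begin{equation}\label{Lq}
\|\cE_0h\|_q\lesssim\|h\|_q\qquad\text{for admissible }h.
\end{equation}

Tile $\RR^n$ by congruent cubes $W$ of diameter $2^\ell$. For $1\le s\le2$ define
\[
\|h\|_{(s)}^s:=\int_{2^\ell}^\infty\sum_W|W|^{1-s/2}\|h(\cdot,r)\|_{L^2(W)}^s\,r^{n-1}dr .
\]
Then $\|h\|_q\lesssim\|h\|_{(q)}$ and $\|h\|_{(p)}\lesssim\|\cN_\ell h\|_p$.

For $r\ge2^\ell$, the function $\psi*\sigma_r*(\one_Wh(\cdot,r))$ is supported in a set of measure $O(2^\ell r^{n-1})$. Also $|\widehat\psi\,\widehat{\sigma_r}|\lesssim r^{(n-1)/2}$, by \eqref{bessel}. By the Cauchy--Schwarz inequality and Plancherel's theorem, this function has $L^1$ norm at most $C2^{\ell/2}r^{n-1}\|h(\cdot,r)\|_{L^2(W)}$. Therefore, for arbitrary $h$ supported in $r\ge2^\ell$,
\begin{equation}\label{L1}
\|\cE_0h\|_1\lesssim2^{-\ell(n-1)/2}\|h\|_{(1)}.
\end{equation}

The norms $\|\cdot\|_{(s)}$ are the $L^s$ norms on a fixed measure space of pairs $(r,W)$, with values in $L^2$ of the unit cube. So we may interpolate between \eqref{Lq} and \eqref{L1}, which gives the claim since $1<p<q$. In the radial case we interpolate the operator $\cE_0\Pi=\Pi\cE_0$, where $\Pi$ averages over rotations in $y$. It satisfies both bounds for all $h$, because $\Pi$ is a contraction on $L^1$ and on $L^q$.

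If $h$ has values in a Hilbert space, let $h_\nu$ be its coordinates in an orthonormal basis. Apply the scalar estimate to $\sum\pm h_\nu$ and average the $p$th powers over the signs. Khintchine's inequality on the left and Jensen's inequality on the right give the result.

For several factors we iterate. Apply the estimate in one variable $x_i$, with the other variables fixed. Then fix $(x_i,z_i)$ and apply the estimate for $S\setminus\{i\}$ to the resulting function, which takes values in $L^2$ of the ball $B(x_i,\ell_i-k_i)$.
\end{proof}

\section{Proofs of Theorems \ref{suff} and \ref{nec}}\label{sec:proofs}

\subsection{A vector-valued estimate}\label{sec:vv}
Let $Z$ be a $\sigma$-finite measure space. For $k\in\ZZ^N$ let $K_k(\zeta,z)$ be a scalar function in $L^p(Z\times X)$. Assume that it is radial in each $z_i$, and that its Fourier transform in $z$ is supported where $1/2\le|\xi_i|\le2$ for all $i$. Write $K_k^S(\zeta,z_S,\xi)$, $\xi\in X_{S'}$, for its Fourier transform in $z_{S'}$. Define
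\[
T_kf(\zeta,x):=\int_XK_k(\zeta,z)f(x-2^{-k}z)\,dz .
\]
For almost every $\zeta$, the function $K_k(\zeta,\cdot)$ is band-limited and in $L^p$, hence in $L^{p'}$. So this integral converges absolutely for $f\in L^p$. Dominated convergence then justifies the decompositions below pointwise.

\begin{prop}\label{vv}
Suppose that for every $S\subseteq[N]$, every $k_S\in\ZZ^S$, and all nonnegative functions $b_{k_{S'}}$ on $X_{S'}$ with $\sum_{k_{S'}}\int b_{k_{S'}}\le1$,
\begin{equation}\label{hyp}
\Big\|\Big(\sum_{k_{S'}}\int_{X_{S'}}|K_k^S(\zeta,z_S,\xi)|^2\,b_{k_{S'}}(\xi)\,d\xi\Big)^{1/2}\Big\|_{L^p(Z\times X_S)}\le A .
\end{equation}
For $S=[N]$ this means $\|K_k\|_{L^p(Z\times X)}\le A$. Then for every finite family of admissible functions $f_k$ with values in a Hilbert space $H$,
\[
\Big\|\Big(\sum_k|T_kf_k|^2\Big)^{1/2}\Big\|_{L^p(Z\times X)}\lesssim A\,\Big\|\Big(\sum_k|f_k|^2\Big)^{1/2}\Big\|_{L^p(X)}.
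\]
\end{prop}

\begin{proof}
We use induction on $N$. For $N=0$ the space $X$ is a point, and the claim is the hypothesis. Let $N\ge1$. Write $\|\cdot\|$ for the norm of $L^p(Z\times X;\ell^2(H))$, and $\|\cdot\|_E$ for the same norm over $Z\times E$.

\emph{Step 1: reduction.} Let $\tilde f_k$ be obtained from $f_k$ by applying the multiplier
\[
\prod_i\tilde\phi(2^{-k_i}|\xi_i|)\big/\widehat{\psi_i}(2^{-k_i}\xi_i).
\]
Then $T_kf_k=\Psi_kT_k\tilde f_k$. The functions $\tilde f_k$ are continuous and admissible, and $|\tilde f_k(y)|\lesssim M|f_k|(x)$ for $y\in B(x,-k)$. Apply Proposition~\ref{atoms} to $\tilde f=(\tilde f_k)$. By the Fefferman--Stein inequality,
\[
\Big(\sum_jc_j^p\Big)^{1/p}\lesssim\Big\|\Big(\sum_k|f_k|^2\Big)^{1/2}\Big\|_p .
\]
It therefore suffices to prove
\begin{equation}\label{goal}
\big\|(\Psi_kT_k\tilde f_k)_k\big\|\lesssim A\Big(\sum_jc_j^p\Big)^{1/p}.
\end{equation}

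Choose a smooth $\theta:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For $\ell\in\NN^S$ put $\chi_\ell(z_S)=\prod_{i\in S}(1-\theta(2^{-\ell_i}|z_i|))$. For $g=(g_k)$ define
\[
(W_{S,\ell}\,g)_k:=\Psi_k\int_X\chi_\ell(z_S)K_k(\zeta,z)\,g_k(\cdot-2^{-k}z)\,dz .
\]
For $S=\emptyset$ there is a single $\ell$, and $(W_\emptyset g)_k=\Psi_kT_kg_k$.

\emph{Step 2: an $L^2$ bound.} For all $S$, $\ell$ and all measurable $E\subseteq X$,
\begin{equation}\label{W2}
\|W_{S,\ell}\,g\|_E\lesssim A\,|E|^\alpha\Big(\sum_k\|g_k\|_2^2\Big)^{1/2}.
\end{equation}
By H\"older's inequality it is enough to bound the norm in $L^p(Z;L^2(X;\ell^2(H)))$. The function $\chi_\ell$ is the Fourier transform of a measure whose total variation is bounded independently of $\ell$. By Minkowski's inequality we may thus replace $\chi_\ell$ by a character, which only translates $\widehat{K_k}$. Plancherel's theorem and \eqref{hyp} for the empty set now give \eqref{W2}.

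\emph{Step 3: an $L^p$ bound.} For $S\ne\emptyset$ and admissible $g$, we claim that
\begin{equation}\label{Wp}
\|W_{S,\ell}\,g\|^p\lesssim A^p2^{-\varepsilon p|\ell|}\sum_{k_S}\int_X\Big(\sum_{k_{S'}}\big(\cN^S_{\ell-k_S}g_k\big)^2\Big)^{p/2}dx .
\end{equation}
Since $\ell^p\subset\ell^2$, we may treat each $k_S$ separately. Fix $k_S$, and put
\[
v_{k_{S'}}(\zeta,z_S;y_S,x_{S'}):=\int_{X_{S'}}K_k(\zeta,z_S,z_{S'})\,(\Psi_{k_{S'}}g_k)(y_S,x_{S'}-2^{-k_{S'}}z_{S'})\,dz_{S'} .
\]
Then $(W_{S,\ell}\,g)_k=\cE_{k_S}(\chi_\ell v_{k_{S'}})$. For fixed $(\zeta,x_{S'})$, apply Lemma~\ref{gain} to the $\ell^2(H)$-valued function $(\chi_\ell v_{k_{S'}})_{k_{S'}}$ of $(y_S,z_S)$. The contribution of $k_S$ to the left side of \eqref{Wp} is then at most
\begin{equation}\label{mid}
C2^{-\varepsilon p|\ell|}\int_{X_S}\int_{Z\times X_S\times X_{S'}}\Big(\sum_{k_{S'}}\|v_{k_{S'}}(\zeta,z_S;\cdot,x_{S'})\|_{H(x_S)}^2\Big)^{p/2}d\zeta\,dz_S\,dx_{S'}\,dx_S .
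\end{equation}
Here $H(x_S)$ is the space of $H$-valued $L^2$ functions on $B(x_S,\ell-k_S)$, with normalized measure.

Now fix $x_S$, and apply the induction hypothesis on $X_{S'}$. The auxiliary measure space is $Z\times X_S$, the Hilbert space is $H(x_S)$, and the kernels are the $K_k$ with $k_S$ fixed. The required condition for a subset $S_1\subseteq S'$ is exactly \eqref{hyp} for $S\cup S_1$. The operators $\Psi_{k_{S'}}$ are dominated by the maximal operator on $X_{S'}$, so the Fefferman--Stein inequality removes them. Thus the inner integral in \eqref{mid} is at most
\[
CA^p\int_{X_{S'}}\Big(\sum_{k_{S'}}\|g_k(\cdot,x_{S'})\|^2_{H(x_S)}\Big)^{p/2}dx_{S'}.
\]
This proves \eqref{Wp}.

\emph{Step 4: the long-range terms.} Put $V_{j,S,\ell}:=W_{S,\ell}\,a^{j,S,\ell}$. For fixed $k$, the functions $a_k^{j,S,\ell}$ with different $j$ have disjoint supports, and $p/2\le1$. Hence \eqref{Wp} and Proposition~\ref{atoms}(c) give, for $S\ne\emptyset$ and any $J\subseteq\ZZ$,
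\begin{equation}\label{far}
\Big\|\sum_{j\in J}V_{j,S,\ell}\Big\|\lesssim A\,2^{-\varepsilon|\ell|/2}\Big(\sum_{j\in J}c_j^p\Big)^{1/p}.
\end{equation}
By \eqref{W2} and Proposition~\ref{atoms}(a), we also have, for all $S$ and all $m\in\ZZ$,
\begin{equation}\label{conc}
\|V_{j,S,\ell}\|_{O_m}\lesssim A\,2^{-(j-m)\alpha}c_j .
\end{equation}

\emph{Step 5: the short-range terms.} Define
\[
R_j:=\sum_{S\subseteq[N]}(-1)^{|S|}\sum_{\ell\in\NN^S}V_{j,S,\ell}.
\]
For $\ell\in\NN^N$ we have $\sum_S(-1)^{|S|}\chi_{\ell_S}(z_S)=\prod_i\theta(2^{-\ell_i}|z_i|)$. So the $k$th component of $R_j$ is $\Psi_k$ applied to
\[
x\mapsto\int_X\prod_{i=1}^N\theta\big(2^{-\ell_i(k,y)}|z_i|\big)\,K_k(\zeta,z)\,a^j_k(y)\,dz,\qquad y=x-2^{-k}z .
\]
A point $y$ contributes to this component only inside $B(y,\ell(k,y)-k+2)$. By Proposition~\ref{atoms}(b), $R_j$ vanishes outside $Z\times O_j$.

Let $m\le j$. For $S=\emptyset$ use \eqref{conc}. For $S\neq\emptyset$ use the geometric mean of \eqref{conc} and \eqref{far} with $J=\{j\}$. The resulting factor $2^{-\varepsilon|\ell|/4}$ is summable in $\ell$, so
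\[
\|R_j\|_{O_m}\lesssim A\,2^{-(j-m)\alpha/2}c_j .
\]
On $O_m\setminus O_{m-1}$ only the terms with $j\ge m$ are nonzero, and $\bigcap_mO_m$ is a null set. By Young's inequality for sequences,
\begin{equation}\label{near}
\Big\|\sum_jR_j\Big\|^p\le\sum_m\Big(\sum_{j\ge m}\|R_j\|_{O_m}\Big)^p\lesssim A^p\sum_jc_j^p .
\end{equation}
Finally,
\[
W_\emptyset\tilde f=\sum_jR_j-\sum_{S\ne\emptyset}(-1)^{|S|}\sum_{\ell\in\NN^S}\sum_jV_{j,S,\ell}.
\]
So \eqref{goal} follows from \eqref{near} and from \eqref{far} with $J=\ZZ$.
\end{proof}

\subsection{Proof of Theorem~\ref{suff}}
For fixed $t$ and $x_S$, the function $\rho\mapsto K^S_{t,\rho}(x_S)$ is bounded and continuous. Every positive measure $\mu$ of mass at most $1$ on $(0,\infty)^{S'}$ is a weak limit of finitely supported ones. So Fatou's lemma and \eqref{AS} give
\begin{equation}\label{mu}
\Big\|\Big(\int|K^S_{t,\rho}|^2\,d\mu(\rho)\Big)^{1/2}\Big\|_{L^p(X_S)}\le A_S(F).
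\end{equation}
Let $Z$ be a point, and let $K_k=K^{[N]}_t$ with $t_i=2^{k_i}$. Then
\[
K^S_k(z_S,\xi)=\prod_{i\in S'}\phi(|\xi_i|)\,K^S_{t_S,\rho}(z_S),\qquad\rho_i=2^{k_i}|\xi_i| .
\]
Hence \eqref{mu} implies \eqref{hyp} with $A=\max_SA_S(F)$.

Let $f$ be admissible, with $\widehat f\in C_c^\infty$ supported where all $\xi_i\ne0$. Such functions are dense in $L^p(X)$, respectively in $L^p_\rad(X)$. We have the finite sum $T_Ff=\sum_kP_kT_kP_kf$. The theorem now follows from \eqref{LP} and Proposition~\ref{vv}. \qed

\subsection{Proof of Theorem~\ref{nec}}
Write $\|T_F\|$ for the norm on $L^p_\rad(X)$. It is invariant under separate dilations of the variables, so we may take $t=(1,\dots,1)$. Define $\eta$ on $X_S$ by $\widehat\eta=\prod_{i\in S}\phi(|\xi_i|)$. If $S=[N]$, then $K^S_t=T_F\eta$ and we are done.

Otherwise, choose on each factor a radial Schwartz function $\omega_i$ with $\omega_i(0)\ne0$ and with $\widehat{\omega_i}$ supported in the unit ball. Let $\cJ_i$ be the function $\cJ$ in dimension $n_i$. For large $R$ define, on $X_{S'}$,
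\[
g_{\rho,R}(x):=\prod_{i\in S'}R^{-n_i/p}(R\rho_i)^{(n_i-1)/2}\,\omega_i(x_i/R)\,\cJ_i(\rho_i|x_i|).
\]
Let $n=\sum_{i\in S'}n_i$ and $E_R=\{x\in X_{S'}:|x_i|\le R\text{ for all }i\}$. By Section~\ref{sec:bessel} we have
\[
|g_{\rho,R}|\le\Gamma_R:=C\prod_{i\in S'}R^{-n_i/p}|x_i/R|^{-(n_i-1)/2}|\omega_i(x_i/R)|,
\]
where $\|\Gamma_R\|_p\lesssim1$ and $\|\Gamma_R\|_2\lesssim R^{-n\alpha}$. The asymptotic formula for $\cJ_i$ gives
\begin{equation}\label{low}
\liminf_{R\to\infty}\|g_{\rho,R}\|_{L^p(E_R)}\ge c>0 .
\end{equation}
The constants $C$ and $c$ do not depend on $\rho$.

Fix finitely many $\rho_\nu$ and $a_\nu$ with $\sum|a_\nu|^2\le1$. Apply $T_F$ to $\eta\otimes\sum\pm a_\nu g_{\rho_\nu,R}$, which is radial in each variable. Khintchine's inequality gives
\begin{equation}\label{kh}
\Big\|\Big(\sum_\nu|a_\nu|^2|T_F(\eta\otimes g_{\rho_\nu,R})|^2\Big)^{1/2}\Big\|_p\lesssim\|T_F\| .
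\end{equation}

The Fourier transform of $g_{\rho,R}$ is supported where $\big||\xi_i|-\rho_i\big|\le1/R$. Since $F$ is uniformly continuous on compact sets, Plancherel's theorem gives
\[
\|T_F(\eta\otimes g_{\rho,R})-K^S_{t,\rho}\otimes g_{\rho,R}\|_2=o(R^{-n\alpha})\qquad(R\to\infty).
\]
Let $E\subset X_S$ be bounded. By H\"older's inequality, this difference tends to zero in $L^p(E\times E_R)$. So on $E\times E_R$ we may replace $T_F(\eta\otimes g_{\rho_\nu,R})$ in \eqref{kh} by $K^S_{t,\rho_\nu}\otimes g_{\rho_\nu,R}$, with an error $o(1)$.

As $p<2$, the reverse Minkowski inequality in $L^{p/2}(E_R)$ gives, for each $x_S$,
\[
\Big\|\Big(\sum_\nu|a_\nu K^S_{t,\rho_\nu}(x_S)|^2|g_{\rho_\nu,R}|^2\Big)^{1/2}\Big\|_{L^p(E_R)}
\ge\Big(\sum_\nu|a_\nu K^S_{t,\rho_\nu}(x_S)|^2\|g_{\rho_\nu,R}\|^2_{L^p(E_R)}\Big)^{1/2}.
\]
Take the $L^p(E)$ norm, let $R\to\infty$ using \eqref{low}, and then let $E$ increase to $X_S$. This yields $A_S(F)\lesssim\|T_F\|$. \qed

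\section{Applications}\label{sec:appl}

For $\omega\in C_c^\infty((0,\infty))$ and $\tau\in\RR$, let $w_\tau$ be the function on $\RR^n$ with Fourier transform $\omega(|\xi|)e^{\ii\tau|\xi|}$. By \eqref{bessel} and integration by parts, for every $D$,
\begin{equation}\label{wave}
|w_\tau(x)|\lesssim_D\jp\tau^{-(n-1)/2}\jp{|x|-|\tau|}^{-D},\qquad\text{and so}\qquad\|w_\tau\|_p\lesssim\jp\tau^{(n-1)\alpha}.
\end{equation}
Suppose $\omega\ne0$. The norm $\|w_\tau\|_2$ is independent of $\tau$. By \eqref{wave}, there is $C_0$ such that half of $\|w_\tau\|_2^2$ is carried by the shell $\Lambda_\tau=\{x:\big||x|-|\tau|\big|\le C_0\}$. Combining this with the pointwise bound gives
\begin{equation}\label{shell}
\|w_\tau\|_{L^p(\Lambda_\tau)}\gtrsim\jp\tau^{(n-1)\alpha}.
\end{equation}

\subsection{Independence of the conditions}

\begin{prop}\label{indep}
Let $1<p<2$, and let $S\subseteq[N]$ be nonempty. There is a bounded continuous $F$ such that $A_S(F)=\infty$ and $A_U(F)<\infty$ for all $U\ne S$.
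\end{prop}

\begin{proof}
Take $F=\sum_{j\ge1}F_j$, where
\[
F_j(\lambda)=\prod_{i\in S}2^{-j(n_i-1)\alpha}\phi(\lambda_i)e^{\ii2^j\lambda_i}\prod_{i\in S'}\phi(2^{-j}\lambda_i).
\]
Each $F_j$ is a tensor product, so \eqref{wave} gives $A_U(F_j)\lesssim\prod_{i\in S\setminus U}2^{-j(n_i-1)\alpha}$. If $U\not\supseteq S$, these bounds are summable. If $U\supsetneq S$, then for each $t$ only boundedly many $j$ contribute to $K^U_{t,\rho}$. In both cases $A_U(F)<\infty$.

Let $\kappa_j=\bigotimes_{i\in S}2^{-j(n_i-1)\alpha}w_{2^j}$, with $\omega=\phi^2$. Let $\Lambda^j\subset X_S$ be the product of the shells $\Lambda_{2^j}$. For large $j$ these sets are disjoint, and $\|\kappa_j\|_{L^p(\Lambda^j)}\gtrsim1$ by \eqref{shell}. Take $t=(1,\dots,1)$.

If $S\ne[N]$, then $K^S_{t,\rho}=\kappa_j$ for $\rho=(2^j,\dots,2^j)$. Using $J$ large values of $j$, with coefficients $J^{-1/2}$, gives $A_S(F)\gtrsim J^\alpha$ for every $J$.

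If $S=[N]$, then $K^S_t=\sum_j\kappa_j$. By \eqref{wave}, the terms $\kappa_{j'}$ with $j'\ne j$ contribute $o(1)$ in $L^p(\Lambda^j)$ as $j\to\infty$. Hence $K_t^S\notin L^p$.
\end{proof}

\begin{prop}\label{example}
Let $N=2$, let $b\ge0$, and let $F_b$ be as in \eqref{Fb}. Then $A_{[2]}(F_b)<\infty$ if $b\ge(n_1-1)\alpha$. In the range of Main Result~\ref{main1} or~\ref{main2}, $T_{F_b}$ is bounded on the corresponding space if and only if $b>n_1\alpha$.
\end{prop}

\begin{proof}
Only $t_1\in[1/4,4]$ matters. Put $\tau=\log t_2$. Then $\widehat{K^{[2]}_t}$ equals $\jp\tau^{-b}e^{\ii t_1\tau|\xi_1|}$ times a function in a bounded subset of $C_c^\infty$, supported in a product of annuli. So $\|K^{[2]}_t\|_p\lesssim\jp\tau^{(n_1-1)\alpha-b}$ by \eqref{wave}. The kernels $K^{\{2\}}_{t,\rho}$ form a bounded set of Schwartz functions, so $A_{\{2\}}(F_b)<\infty$.

It remains to consider $K^{\{1\}}_{t,\rho}=\jp\tau^{-b}w_{t\tau}$, where now $\tau=\log\rho$ and $\omega=\phi\,\phi(t\,\cdot)$. By \eqref{wave},
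\[
\sum_\nu|a_\nu K^{\{1\}}_{t,\rho_\nu}(x)|^2\lesssim\jp x^{-2b-n_1+1}v(|x|),\qquad v(r):=\sum_\nu|a_\nu|^2\jp{r-t|\tau_\nu|}^{-2}.
\]
Since $\int v\lesssim1$, H\"older's inequality bounds $A_{\{1\}}(F_b)$ by a constant times the $L^{1/\alpha}(0,\infty)$ norm of $\jp r^{(n_1-1)\alpha-b}$. This is finite if $b>n_1\alpha$.

Conversely, take $t=1$ and $\tau_\nu=3C_0\nu$ for $\nu\ge1$. By \eqref{shell},
\[
A_{\{1\}}(F_b)^p\gtrsim\sum_\nu|a_\nu|^p\,\nu^{((n_1-1)\alpha-b)p}.
\]
The supremum over $\sum|a_\nu|^2\le1$ is finite only if $(\nu^{(n_1-1)\alpha-b})\in\ell^{1/\alpha}$, that is, only if $b>n_1\alpha$.
\end{proof}

\subsection{Riesz-transform-like operators}
The operators $L_1^{\gamma_1}L_2^{\gamma_2}(L_1+L_2)^{-\gamma_1-\gamma_2}$ and $\sqrt{L_1}(\sqrt{L_1}+\ii L_2)^{-1}$ considered in \cite{CDLWY} have multipliers of the form $h(\lambda_1\lambda_2^{-a})$, with $a=1$ and $a=2$. For this whole class of multipliers a single condition suffices.

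\begin{prop}\label{riesz}
Let $N=2$, and let $n_1,n_2,p$ be as in Main Result~\ref{main1}. Let $F(\lambda)=h(\lambda_1\lambda_2^{-a})$, where $a\ne0$ and $h$ is bounded and continuous. Then
\[
\|T_F\|_{L^p(X)\to L^p(X)}\approx\sup_t\|K_t^{[2]}\|_p,
\]
with constants depending also on $a$.
\end{prop}

\begin{proof}
Let $A=A_{[2]}(F)$. We must show that $A_{\{i\}}(F)\lesssim A$ for $i=1,2$.

Let $g$ be radial on $\RR^n$, with $\widehat g$ supported in $\{|\xi|\le2\}$. Then $|g|^p\lesssim|g|^p*\jp\cdot^{-2n}$, and averaging over spheres gives $|g(x)|^p\lesssim\jp x^{1-n}\|g\|_p^p$. Hence $\|\jp x^{(n-1)\alpha}g\|_2\lesssim\|g\|_p$. Put $\beta_i=(n_i-1)\alpha$. Applying this in each variable, with Minkowski's inequality in between, we get
\[
\big\|\jp{x_1}^{\beta_1}\jp{x_2}^{\beta_2}K_t^{[2]}\big\|_2\lesssim A .
\]

For a radial function supported in a fixed annulus, the Sobolev norms of the function and of its profile in the variable $u=\log|\xi|$ are equivalent. Put $H_\tau(u)=h(e^{u+\tau})$, and let $\omega\in C_c^\infty(\RR)$ be nonzero. By a partition of unity, the function
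\[
(\omega H_\tau)(u_1-au_2)\,\omega(u_2)
\]
has norm $O(A)$ in the mixed Sobolev space $W^{(\beta_1,\beta_2),2}(\RR\times\RR)$, uniformly in $\tau$. Its Fourier transform is $\widehat{\omega H_\tau}(\xi_1)\,\widehat\omega(\xi_2+a\xi_1)$. Integrating first in $\xi_2$ gives
\[
\sup_\tau\|\omega H_\tau\|_{W^{s,2}(\RR)}\lesssim A,\qquad s=\beta_1+\beta_2 .
\]
Consequently $\|\jp{x_i}^sK^{\{i\}}_{t,\rho}\|_2\lesssim A$ for all $t$ and $\rho$. Since $s>n_i\alpha$, we have $\jp\cdot^{-s}\in L^{1/\alpha}(\RR^{n_i})$, and H\"older's inequality gives $A_{\{i\}}(F)\lesssim A$. Also $A_\emptyset(F)\lesssim A$ by Section~\ref{sec:bessel}. The result follows from Main Result~\ref{main1}.
\end{proof}

\end{document}
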